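\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bb}{\mathsf{b}}

\begin{document}

\title[Optimal $L^p$ resolvent estimates]{Optimal $L^p$ resolvent estimates for randomly perturbed elliptic operators on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On an arbitrary compact manifold without boundary, we multiply $(-\Delta_g)^{m/2}$ by a random function which differs from $1$ by about $\la^{-1/2}$ and varies at the scale $\la^{-1}$. We prove that, with overwhelming probability, the uniform $L^p$ resolvent estimate at frequency $\la$ then holds up to distance $\la^\delta$ from the real axis, for any $\delta>0$. The deterministic theory requires distance $\la^{m-1}$, and no operator admits a distance tending to zero. We also prove that all eigenfunctions at these frequencies satisfy $\|u\|_{L^\infty}\le\la^\delta\|u\|_{L^2}$.
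\end{abstract}

\maketitle

\section{Introduction and statement of results}

The aim of this paper is to show that, on any compact manifold, a small random change in the coefficients of an elliptic operator enlarges the spectral region in the uniform $L^p$ resolvent estimates to essentially the largest one possible. The same change makes the eigenfunctions essentially bounded.

Let $(M,g)$ be a compact connected $C^\infty$ Riemannian manifold without boundary, of dimension $n\ge2$, and let $m\ge2$ be even. For $n>m$, Krupchyk and Uhlmann \cite[Theorem 1.1]{KU} proved the estimate
\begin{equation}\label{res}
\|u\|_{L^{\frac{2n}{n-m}}(M)}\le C\|(P-\zeta)u\|_{L^{\frac{2n}{n+m}}(M)},\quad u\in C^\infty(M),
\end{equation}
for a class of operators containing $P=(-\Delta_g)^{m/2}$. The constant is uniform in $\zeta=z^m$, provided that $z$ lies in the sector $0<\arg z<2\pi/m$, at distance at least $1$ from its boundary. The case $m=2$ is due to \cite{DKS}, and its Euclidean model to \cite{KRS}. When $\Re\zeta\sim\la^m$, the condition on $\zeta$ amounts to $|\Im\zeta|\gtrsim\la^{m-1}$, and on Zoll manifolds it cannot be relaxed \cite{BSSY,KU}.

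In the opposite direction, let $u$ be an eigenfunction of $P$ with eigenvalue $\Re\zeta$. Then \eqref{res} and H\"older's inequality force $|\Im\zeta|\gtrsim1$. Thus the best region one can hope for is the exterior of a strip. How much of the gap between $\la^{m-1}$ and $1$ can be closed has been the main question in the subject since \cite{DKS}. For $m=2$, a factor $\log\la$ is gained in nonpositive curvature \cite{BSSY} and under more general dynamical assumptions \cite{Cu}. On flat tori a power of $\la$ is gained \cite{BSSY,Hi,GM}. There the region $|\Im\zeta|\ge\la^\delta$ is conjectured in \cite{Hi}, and it would imply the discrete restriction conjecture at the exponent $2n/(n-2)$.

There is a similar gap for eigenfunctions of frequency $\la$. The universal bound for $\|u\|_{L^\infty}/\|u\|_{L^2}$ is $\la^{(n-1)/2}$, while Sarnak \cite{Sa} conjectured $\la^\delta$ on negatively curved surfaces. For Hecke eigenfunctions on arithmetic surfaces one has $\la^{5/12+\delta}$ \cite{IS}. Closest to our setting is the work of Ingremeau and Vogel \cite{IV}. In negative curvature they gain a power, reaching $\la^{5/14+\delta}$ on surfaces, after adding to the Laplacian a random pseudodifferential operator depending on $\la$. Related results are obtained in \cite{BL,ChG} by rotating groups of eigenfunctions at random, which is a nonlocal operation.

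Let us describe our perturbation. Let $\mu_j$ be the eigenvalues of $\sqrt{-\Delta_g}$, let $e_j$ be corresponding real orthonormal eigenfunctions, and let $\xi_j$ be independent standard Gaussian variables. Fix an even $\chi\in C_0^\infty(\R;[0,1])$ with $\chi=1$ on $[-7,7]$, and set
\begin{equation}\label{model}
V_\la=\la^{-\frac{n+1}2}\log\la\sum_j\chi(\mu_j/\la)\xi_je_j,\qquad
P_\la=(1+V_\la)^{-1}(-\Delta_g)^{m/2}.
\end{equation}
Thus $V_\la$ is a multiple of white noise, smoothed at the scale of the wavelength. We say that an event holds \emph{with overwhelming probability} if it fails with probability $O(\la^{-k})$ for every $k$. The variance of $V_\la(x)$ is $O(\la^{-1}\log^2\la)$. Hence, by the Gaussian tail bound and Bernstein's inequality,
\begin{equation}\label{small}
\|V_\la\|_{C^\alpha(M)}\le C\la^{\alpha-1/2}\log^2\la,\quad 0\le\alpha\le1,
\end{equation}
with overwhelming probability. On this event, and for large $\la$, $P_\la$ is an elliptic differential operator with smooth coefficients, self-adjoint with respect to $(1+V_\la)dv_g$. When $n=m=2$, it is the positive Laplacian of the metric $(1+V_\la)g$.

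Our main result is as follows. No assumption is made on the geometry of $M$.

\begin{thm}\label{thm1}
Let $n>m$. There is a constant $C$ such that for each $\delta>0$, with overwhelming probability, the estimate \eqref{res} holds for $P=P_\la$ and all $\zeta$ with
\[
\la^m\le\Re\zeta\le2\la^m,\qquad|\Im\zeta|\ge\la^\delta.
\]
\end{thm}

As we have seen, $\delta$ cannot be taken negative. Our second result concerns spectral windows of every length. We write $q_n=2(n+1)/(n-1)$.

\begin{thm}\label{thm2}
Let $n\ge2$, $q_n\le q\le\infty$ and $\delta>0$. With overwhelming probability, every interval $I\subset[\la^m,2\la^m]$ satisfies
\begin{equation}\label{proj}
\|1_I(P_\la)\|^2_{L^2(M)\to L^q(M)}\le\la^\delta\big(1+|I|\,\la^{n(1-2/q)-m}\big).
\end{equation}
In particular, with overwhelming probability, every eigenfunction of $P_\la$ with eigenvalue in $[\la^m,2\la^m]$ satisfies
\[
\|u\|_{L^\infty(M)}\le\la^\delta\|u\|_{L^2(M)}.
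\]
\end{thm}

For $|I|=\la^{m-1}$, \eqref{proj} is Sogge's spectral cluster estimate, up to $\la^\delta$. The theorem says that it improves at the expected rate as $I$ shrinks, down to the mean eigenvalue spacing $\la^{m-n}$. Both theorems also hold for the Schr\"odinger operator $(-\Delta_g)^{m/2}+\la^mV_\la$, with the same proofs.

We stress that, as in \cite{IV}, the perturbation depends on $\la$, and the conclusions concern frequencies comparable to $\la$. The conjectures above, which are about a fixed smooth operator, are not settled here. For a fixed rough metric we have the following consequence.

\begin{cor}\label{cor}
Let $n=2$ and $0<\alpha<1/2$. For a residual set of $f$ in the closure of $C^\infty(M;\R)$ in $C^\alpha(M)$, there is a sequence $\la_k\to\infty$ such that all eigenfunctions of $-\Delta_{e^fg}$ with eigenvalue in $[\la_k^2,2\la_k^2]$ satisfy $\|u\|_{L^\infty}\le\la_k^{1/k}\|u\|_{L^2}$.
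\end{cor}

To prove these results we switch on the perturbation along a Brownian motion, while the spectral parameter approaches the real axis. This device comes from random matrix theory \cite{SW,YY}, as does the use of the resolvent to prove delocalization \cite{EScY}. The difficulty is that our perturbation is a multiplication operator, so that it contains only about $\la^n$ independent variables. Direct estimates then lose a fixed factor each time the distance to the real axis is halved, and they reach only a small power beyond the mean free time. This is the range of the quantum diffusion results \cite{ESaY,BDH} for the Anderson model.

The new ingredient is Lemma \ref{squares}. If $F(x,y)$ is the frequency localized resolvent kernel, then the operators with kernels $|F|^2$ and $F^2$ satisfy Riccati equations, with errors that stay small \emph{in operator norm} down to the eigenvalue spacing. Equations for $|F|^2$ appear in \cite{EKYY,YY,BDH}, and matrix concentration was applied to the Anderson model in \cite{BDH}. To pass to $L^p$ bounds, we adapt to stochastic integrals the chaining arguments of \cite{RV,Bo,HR} for the restricted isometry property.

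Theorem \ref{thm1} is proved in Section \ref{sec2}. Section \ref{sec3} deduces Theorem \ref{thm2} and Corollary \ref{cor} from the same estimates.

\section{Proof of Theorem \ref{thm1}}\label{sec2}

\subsection{A stochastic equation for the resolvent}
We replace $g$ by $\la^2g$. From now on the distance $d=d(x,y)$, integrals, kernels and norms refer to this metric, whose volume is $N\sim\la^n$. We put $Q=\sqrt{-\Delta}$ and let $\mu_j,e_j$ denote its eigenvalues and real orthonormal eigenfunctions. Then \eqref{model} becomes
\[
V=\kappa\sum_j\chi(\mu_j)\xi_je_j,\quad\kappa=\la^{-1/2}\log\la,\qquad P_\la=\la^m\cP,\quad\cP=(1+V)^{-1}Q^m.
\]
The estimate \eqref{res} for $(P_\la,\zeta)$ is equivalent to \eqref{res} for $(\cP,\la^{-m}\zeta)$.

We identify operators with their kernels. The transpose of $S$ is $S^t$, and $S\odot S'$ is the operator with kernel $S(x,y)S'(x,y)$. We write $\|S\|_{p\to q}$ for the $L^p\to L^q$ norm, and
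\[
\|S\|_{\rm S}=\|S\|_{1\to1}+\|S\|_{\infty\to\infty},\qquad\|S\|_*=\|S\|_{1\to2}+\|S\|_{2\to\infty}.
\]
Then $\|S\|_{p\to p}\le\|S\|_{\rm S}$ for all $p$, and
\begin{equation}\label{schur}
\|S\odot S'\|_{\rm S}\le\|S\|_*\|S'\|_*,\qquad\|S\odot S'\|_{\rm S}\le\|S\|_{\rm S}\|S'\|_{1\to\infty}.
\end{equation}
The notation $x\prec y$ means that, for each $\omega>0$, $x\le\la^\omega y$ with overwhelming probability. We always take $\la$ large.

Fix an even $\beta\in C_0^\infty((-3,3);[0,1])$ equal to $1$ on $[-2,2]$. We write $\beta$ also for $\beta(Q)$, and we set $\Pi=1_{[0,3]}(Q)$ and $K=\chi(Q)^2$. Fix $0<a\le1/(4n+4)$, and let
\begin{equation}\label{range}
\eps=\la^{-a},\qquad z=E+i\eta,\qquad\tfrac12\le E\le3,\qquad\eps^{-4}N^{-1}\le\eta\le\kappa^2.
\end{equation}
All estimates below are uniform in such $z$. For $\Im w>0$ define an even function $k_w$ by
\[
k_w(|\xi|)=(2\pi)^{-n}\int_{\R^n}\frac{\chi(|\xi-\xi'|)^2}{|\xi'|^m-w}\,d\xi',\quad\xi\in\R^n.
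\]
This is a symbol of order $-m$, which depends smoothly on $w$ up to the real axis near $[1/2,3]$. Let $\sigma=k_{E+i0}(E^{1/m})$. Since $\chi=1$ on $[0,7]$,
\[
\gamma:=\Im\sigma=\pi(2\pi)^{-n}\int_{\R^n}\delta(|\xi|^m-E)\,d\xi\sim1.
\]

Let $\bb_j$ be independent Brownian motions and $T=E^2\kappa^2$. (For the Schr\"odinger operator one takes $T=\kappa^2$.) For $0\le s\le T$ set
\begin{gather*}
W_s=\sum_j\chi(\mu_j)\bb_j(s)e_j,\qquad z_s=z+(T-s)\sigma,\qquad\eta_s=\Im z_s,\\
G_s=(Q^m+W_s-z_s)^{-1},\qquad A_s=G_s\beta,\qquad F_s=\beta G_s\beta,\qquad R_s=F_s-F_0.
\end{gather*}
Thus $G_T$ has the law of $(Q^m-EV-z)^{-1}$. We often omit the index $s$ on operators, but never on $\eta_s$. We have $\eta_0\sim\kappa^2$ and $d\eta_s/ds=-\gamma$, so that
\[
\int_0^T\eta_s^{-1}ds\le C\log\la,\qquad\int_0^s\eta_{s'}^{-1-r}ds'\le C_r\eta_s^{-r},\quad r>0.
\]
The kernels of $G$ and $F$ are symmetric, and the resolvent identity gives
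\begin{equation}\label{ward}
\eta_s\|Af\|_2^2=\Im\langle Ff,f\rangle,\qquad\eta_s\|A(\cdot,x)\|_2^2=\Im F(x,x).
\end{equation}
By It\^o's formula, $dG=-G\,dW\,G+GDG\,ds$, where $D=K\odot G-\sigma$. Therefore
\begin{equation}\label{ito}
R_s=X_s+\int_0^sY\,ds',\qquad X_s=-\int_0^sA^t\,dW\,A,\qquad Y=A^tDA.
\end{equation}

Both theorems will follow from the next result.

\begin{prop}\label{main}
Assume \eqref{range}. Then
\begin{itemize}
\item[(i)] $\|R_T\|_{1\to\infty}\le\eps$ with overwhelming probability;
\item[(ii)] $\|F_T\|_{q'\to q}\prec1+N^{2/q-1}\eta^{-1}$ for each $q_n\le q\le\infty$.
\end{itemize}
\end{prop}

We shall use three standard inequalities for a martingale $\mathcal M=\sum_j\int Z_j\,d\bb_j$ with bounded predictable integrands.
\begin{itemize}
\item[(M1)] If the $Z_j$ are complex numbers, the probability that $\int\sum|Z_j|^2ds\le\varsigma^2$ and $\sup|\mathcal M|\ge t\varsigma$ is at most $4e^{-t^2/4}$.
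\item[(M2)] If the $Z_j$ are $r\times r$ matrices and $\int(\|\sum Z_j^*Z_j\|+\|\sum Z_jZ_j^*\|)ds\le\varsigma^2$ surely, then $\sup\|\mathcal M\|\ge t\varsigma$ has probability at most $2re^{-t^2/2}$; see \cite{BGM}.
\item[(M3)] If the $Z_j$ belong to $L^q$, with $2\le q<\infty$, and $k\ge1$, then
\[
\mathbb E\sup\|\mathcal M\|_q^{2k}\le C_{q,k}\,\mathbb E\Big(\int\Big\|\sum|Z_j|^2\Big\|_{q/2}ds\Big)^k;
\]
see \cite{NVW}.
\end{itemize}
By Bessel's inequality, $\int\!\int_Mh_s\,dW_s$ has quadratic variation at most $\int\|h_s\|_2^2\,ds$.

The kernels of $F$, $X$ and $Y$ have their spectrum in $[0,3]$ in each variable, and their norms are bounded by a power of $\la$. The same is then true of their Lipschitz constants. Hence a bound that holds with overwhelming probability at each point holds at all points simultaneously. Bounds involving $\eta_s$ are made uniform in $s$ by splitting $[0,T]$ into $O(\log\la)$ intervals on which $\eta_s$ varies by a factor of two. We use these remarks without further comment.

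\subsection{Estimates for the unperturbed resolvent}
For an even function $f$, let $\check f(|x|)$ be the inverse Fourier transform of $f(|\xi|)$ on $\R^n$. We write $F_0=f_0(Q)$, where $f_0(t)=\beta(t)^2/(t^m-z_0)$. The following facts are classical.

\begin{lem}\label{classical}
{\rm(a)} If $f$ lies in a bounded set of even symbols of order $-2$, then $\|f(Q)\|_{\rm S}\le C$ and $\|f(Q)-\check f(d)\|_{\rm S}\le C\la^{-1/2}$. If $f$ lies in a bounded set of even functions in $C_0^\infty(\R)$, then also $|f(Q)(x,y)|\le C_k(1+d)^{-k}$ and $f(Q)(x,y)=\check f(d)+O(\la^{-1/2})$.

{\rm(b)} If $u=\Pi u$ and $u'=\Pi u'$, then $\|(I-K)(uu')\|_\infty\le C_k\la^{-k}\|u\|_2\|u'\|_2$.

{\rm(c)} We have $F_0(x,y)=\check f_0(d)+O(\la^{-1/2})$. For $d\ge1$ and $\mu=z_0^{1/m}$,
\[
F_0(x,y)=d^{-\frac{n-1}2}e^{i\mu d}\mathsf a(x,y)+O(d^{-n}).
\]
Here $\mathsf a$ is supported where $d$ is less than half the injectivity radius, $|\nabla^k\mathsf a|\le C_kd^{-k}$, and $|\mathsf a|\ge1/C$ for $C\le d\le1/\eta_0$.
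\end{lem}

Part (a) expresses that $f(Q)$ is a semiclassical pseudodifferential operator with principal symbol $f(|\xi|_g)$ and parameter $1/\la$. Part (b) holds because the semiclassical wave front set of $uu'$ lies in $\{|\xi|_g\le6\}$. See \cite{Zw,So1} for this calculus. For (c), note that $f_0(t)$ is the sum of $2m^{-1}\mu^{2-m}(t^2-\mu^2)^{-1}$ and a symbol of order $-2$. As $\la\Im\mu\sim\log^2\la$, its Fourier transform is $O(\la^{-\infty})$ at times larger than any fixed multiple of $\la$. So $F_0$ is given by the Hadamard parametrix, whose leading term is $(1+O(d^2/\la^2))\check f_0(d)$, and (c) follows from the asymptotics of Hankel functions; see \cite{So2,DKS,BSSY}.

\begin{lem}\label{initial}
{\rm(i)} We have $|F_0(x,y)|\le C(1+d)^{-(n-1)/2}$ and $\Im F_0(x,x)=\gamma+O(\la^{-1/3})$. Moreover, $\|F_0\|_{q'\to q}\le C\log\la$ for $q\ge q_n$.

{\rm(ii)} $\|(K\odot G_0-\sigma)u\|_2\le C\|(Q^m-E)u\|_2+C\la^{-1/3}\|u\|_2$.

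{\rm(iii)} $\|F_0\odot F_0\|_{2\to2}\le C\la^{1/2}$.

{\rm(iv)} There is $\eta_*=\eta_0(\log\la)^{-C}$ such that, whenever $\int f=0$,
\[
\|(F_0\odot\overline{F_0})f\|_2\le\gamma(\eta_0+\eta_*)^{-1}\|f\|_2.
\]
\end{lem}

\begin{proof}
(i) The first two claims follow from Lemma \ref{classical}(c). After rescaling, Sogge's spectral cluster estimate \cite[Theorem 5.1.1]{So1} reads $\|1_{[t,t+1/\la]}(Q)\|_{q'\to2}^2\le C/\la$ for $t\le3$. Summing over the clusters gives the third claim.

(ii) We have $G_0=F_0+f_1(Q)$, where $f_1$ is a symbol of order $-m$. By Lemma \ref{classical} and \eqref{schur}, up to errors $O(\la^{-1/2})$ in the norm $\|\cdot\|_{\rm S}$, we may replace $K$, $F_0$ and $f_1(Q)$ in $K\odot G_0$ by the corresponding Euclidean kernels. Their product is $\check k_{z_0}(d)$. Using Lemma \ref{classical}(a) again, we get $\|K\odot G_0-k_{z_0}(Q)\|_{\rm S}\le C\la^{-1/2}$. It remains to note that $|k_{z_0}(t)-\sigma|\le C(|t^m-E|+\kappa^2)$.

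(iii) Up to a kernel with bounded $\|\cdot\|_{\rm S}$ norm, $F_0(x,y)^2$ equals $d^{1-n}e^{2i\mu d}\mathsf a^2$, cut off to $d\ge1$. The mixed Hessian of $d$ has rank $n-1$. H\"ormander's $L^2$ estimate for oscillatory integrals \cite[Theorem 2.1.1]{So1}, applied in $n-1$ variables after rescaling, bounds the dyadic piece $d\sim r$ by $Cr^{1-n}r^{(n+1)/2}\le Cr^{1/2}$. We sum over dyadic $r\le C\la$.

(iv) The kernel $S=\gamma^{-1}\eta_0F_0\odot\overline{F_0}$ is symmetric and nonnegative. By \eqref{ward} and (i), $S1\le1+C\la^{-1/3}$. Let $r=1/\eta_0$. Lemma \ref{classical}(c) gives $S(x,y)\ge r^{-n}/C$ for $C\le d\le r$. Hence the kernel of $S^2$ is at least $r^{-n}/C$ for $d\le r$. Cover $M$ by $O((\la/r)^n)$ balls of radius $r/4$, and compare the averages of $f$ along chains of intersecting balls. Since $\la/r\sim\log^2\la$, we obtain, for $\int f=0$,
\[
\mathcal E(f):=\frac12\iint(S^2)(x,y)|f(x)-f(y)|^2dxdy\ge(\log\la)^{-C}\|f\|_2^2.
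\]
The claim follows from $\|Sf\|_2^2=\int(S^21)|f|^2-\mathcal E(f)$.
\end{proof}

\subsection{Elimination of the high frequencies}
Let $\tau_1$ be the first time at which
\[
\|W_s\|_\infty=\la^{-1/3}\quad\text{or}\quad\|R_s\|_{1\to\infty}=\eps.
\]
Here and below, a stopping time is set equal to $T$ if the event in question does not occur. With overwhelming probability the first alternative never occurs, since $W_s(x)$ has variance $O(\kappa^2)$. Our first goal is to exclude the second.

Let $B=B_s=(I-\beta)(Q^m-z_s)^{-1}$. By Lemma \ref{classical}(a), $\|B\|_{\rm S}\le C$, $\|B-B_0\|_{\rm S}\le C\kappa^2$, and $\|B\beta\|_{p\to q}\le C$ for $p\le q$. From $(I-\beta)G=B(I-WG)$ and its transpose we get, for $s\le\tau_1$,
\begin{gather}
A=F+B\beta-BWA,\label{ell1}\\
A=(I+BW)^{-1}(F+B\beta),\qquad G=(A+B)(I+WB)^{-1}.\label{ell2}
\end{gather}
The two inverses are bounded on every $L^p$. In particular,
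\begin{equation}\label{AF}
\|A\|_{p\to q}\le C(\|F\|_{p\to q}+1),\quad p\le q.
\end{equation}
Let $v_s(x)=R_s(x,x)$, which we also regard as a multiplication operator.

\begin{lem}\label{apriori}
For $s\le\tau_1$ we have
\begin{gather}
\|A\|_*+\|F\|_*\le C\eta_s^{-1/2},\qquad\|A-F\|_*\le C\la^{-1/3}\eta_s^{-1/2},\label{a1}\\
|A(x,y)|\le C(1+d)^{-1/2}+C\eps,\qquad\int|F(x,y)|^2dy=\frac{\gamma+O(\eps)}{\eta_s},\label{a2}\\
\|DAf\|_2\le C\eps\|Af\|_2+C\|\beta f\|_2,\label{a3}\\
\|Y\|_{1\to\infty}\le C\eps\eta_s^{-1},\qquad\|Y\|_*\le C\eps\eta_s^{-3/2},\label{a4}\\
\|Y-FvF\|_{1\to\infty}\le C\la^{-1/3}\eta_s^{-1}.\label{a5}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{ward} and Lemma \ref{initial}(i), $\|A(\cdot,x)\|_2^2=(\gamma+O(\eps))/\eta_s$. Now $F=\beta A$ is symmetric, and $1\le\la^{-1/3}\eta_s^{-1/2}$. So \eqref{a1} and \eqref{a2} follow from \eqref{ell1} and \eqref{AF}.

Next, \eqref{ell1} and \eqref{ell2} give
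\begin{align*}
G-G_0-R={}&\big[(B-B_0)\beta-BWA-AWB(I+WB)^{-1}\big]\\
&+\big[B-B_0-BWB(I+WB)^{-1}\big].
\end{align*}
The first bracket is $O(\la^{-1/3})$ in $\|\cdot\|_{1\to\infty}$, and the second is $O(\la^{-1/3})$ in $\|\cdot\|_{\rm S}$. By \eqref{schur}, $\|K\odot(G-G_0-R)\|_{\rm S}\le C\la^{-1/3}$. Moreover,
\[
(Q^m-E)Af=\beta f+(z_s-E-W)Af.
\]
Lemma \ref{initial}(ii) therefore shows that
\begin{equation}\label{DR}
\|(D-K\odot R)Af\|_2\le C\la^{-1/3}\|Af\|_2+C\|\beta f\|_2.
\end{equation}
As $\|K\odot R\|_{\rm S}\le C\eps$, we obtain \eqref{a3}. Taking $f=\delta_x$ gives $\|DA\|_{1\to2}\le C\eps\eta_s^{-1/2}$. This implies \eqref{a4}, because $Y$ is symmetric and $\|A\|_{2\to2}\le\eta_s^{-1}$.

Finally, by \eqref{DR} and \eqref{a1}, the kernel of $Y$ differs from that of $F(K\odot R)F$ by $O(\la^{-1/3}\eta_s^{-1})$. Lemma \ref{classical}(b), applied for fixed $w$ and $y$, gives
\[
\int K(w,w')R(w,w')F(w',y)\,dw'=v(w)F(w,y)+O(\la^{-\infty}).
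\]
This proves \eqref{a5}.
\end{proof}

\subsection{Bounds for the squares of the resolvent kernel}
Let $J$ be the orthogonal projection onto the constants, and set
\[
U^-=F\odot F,\qquad U^+=F\odot\overline F,\qquad\theta_s=\frac{\eta_s}{\eta_s+\eta_*}+\eps^{1/2}.
\]

\begin{lem}\label{squares}
With overwhelming probability, for all $s\le\tau_1$,
\begin{equation}\label{sq}
\|U^-\|_{2\to2}\le\eps^{1/2}\eta_s^{-1},\qquad\|U^+-\gamma\eta_s^{-1}J\|_{2\to2}\le C\theta_s\eta_s^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Let $\#$ denote either the identity or complex conjugation, and let $U=F\odot F^\#$. By \eqref{ito} and It\^o's formula,
\[
dU=(Y\odot F^\#+F\odot Y^\#+\mathcal C)\,ds+\sum_j(Z_j+Z_j^\#)\,d\bb_j,
\]
where $Z_j=-\chi(\mu_j)(A^te_jA)\odot F^\#$ and
\[
\mathcal C(x,y)=\int(Kh)h^\#,\qquad h=A(\cdot,x)A(\cdot,y).
\]

\emph{The drift.} By \eqref{schur}, \eqref{a1} and \eqref{a4}, $\|Y\odot F^\#\|_{\rm S}\le C\eps\eta_s^{-2}$. Let $h_0=F(\cdot,x)F(\cdot,y)$. Lemma \ref{classical}(b) gives
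\[
\int(Kh_0)h_0^\#=\int h_0h_0^\#+O(\la^{-\infty}),
\]
and the last integral is the kernel of the operator $U^2$ at $(x,y)$. Replacing $h$ by $h_0$ in $\mathcal C$ makes an error of at most $\|h-h_0\|_2(\|h\|_2+\|h_0\|_2)$. By \eqref{a1},
\[
\int\|h-h_0\|_2^2\,dy\le C\la^{-2/3}\eta_s^{-2},\qquad\int(\|h\|_2^2+\|h_0\|_2^2)\,dy\le C\eta_s^{-2}.
\]
Using the Cauchy--Schwarz inequality and the symmetry in $x,y$, we see that the drift equals $U^2+O(\eps\eta_s^{-2})$ in $\|\cdot\|_{\rm S}$.

\emph{The martingale.} We claim that
\begin{equation}\label{var}
\sum_j\|Z_jf\|_2^2\le C\eps^2\eta_s^{-3}\|f\|_2^2.
\end{equation}
Put $H(w,y)=\int A(w,x)f(x)F^\#(x,y)\,dx$. Then
\[
Z_jf(y)=-\chi(\mu_j)\int e_j(w)A(w,y)H(w,y)\,dw.
\]
By Bessel's inequality and \eqref{a2}, the left side of \eqref{var} is at most
\begin{equation}\label{split}
\iint|A(w,y)|^2|H(w,y)|^2dwdy\le C\eps^2\iint|H|^2+C\iint_{d(w,y)\le\eps^{-2}}|H|^2.
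\end{equation}
Expanding the square, $\iint|H|^2$ is the quadratic form, evaluated at $f$, of the kernel
\[
\Big(\int A(w,x)\overline{A(w,x')}\,dw\Big)\Big(\int F^\#(x,y)\overline{F^\#(x',y)}\,dy\Big).
\]
Each factor has $\|\cdot\|_*$ norm at most $C\eta_s^{-1}\eta_s^{-1/2}$. Thus $\iint|H|^2\le C\eta_s^{-3}\|f\|_2^2$ by \eqref{schur}.

For the last term in \eqref{split}, we use $|H(w,y)|^2\le H_1(w)H_2(y)$, where $H_1=(A\odot\overline A)|f|$ and $H_2=U^+|f|$. Both functions have $L^2$ norm at most $C\eta_s^{-1}\|f\|_2$. The term is therefore at most $C\eps^{-2n}\eta_s^{-2}\|f\|_2^2$. Since $\eta_s\le\la^{-1/2}\le\eps^{2n+2}$, we have proved \eqref{var}. The kernels $Z_j$ are symmetric, so \eqref{var} also holds for $Z_j^*$ and $Z_j^\#$.

By Lemma \ref{classical}(b), $U$ and $U^2$ change by $O(\la^{-\infty})$ when multiplied on both sides by $K$, and $K$ has rank $O(N)$. We multiply the equation for $U$ in this way and apply (M2) with $t=\log\la$. With overwhelming probability, for all $s\le\tau_1$,
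\begin{equation}\label{riccati}
\Big\|U_s-U_0-\int_0^sU^2ds'\Big\|_{2\to2}\le C\eps\eta_s^{-1}\log\la.
\end{equation}

\emph{The Riccati equation.} Lemma \ref{initial}(iii) gives $\|U_0^-\|_{2\to2}\le\eps\eta_0^{-1}$. As long as $\|U^-\|_{2\to2}\le\eps^{1/2}\eta_s^{-1}$, the inequality \eqref{riccati} improves this bound to $C\eps\eta_s^{-1}\log\la$. The first estimate in \eqref{sq} follows by continuity.

The operator $U^+$ is self-adjoint, and $\|U^+J-\gamma\eta_s^{-1}J\|_{2\to2}\le C\eps\eta_s^{-1}$ by \eqref{a2}. It is therefore enough to bound $u(s)=\|(I-J)U^+(I-J)\|_{2\to2}$. Compressing \eqref{riccati} by $I-J$, we get
\[
u(s)\le u(0)+\int_0^su^2ds'+C\eps\eta_s^{-1}\log\la.
\]
The function $u_*(s)=\gamma/(\eta_s+\eta_*)$ solves $u_*'=u_*^2$, and $u(0)\le u_*(0)$ by Lemma \ref{initial}(iv). Hence $y=\max(u-u_*,0)$ satisfies
\[
y(s)\le\int_0^s(2u_*+y)y\,ds'+C\eps\eta_s^{-1}\log\la.
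\]
As long as $y\le\eps^{1/2}\eta_s^{-1}$, we have $\int(2u_*+y)ds'\le2\log(\eta_0/\eta_*)+C$. Gr\"onwall's inequality then gives $y\le\eps\eta_s^{-1}(\log\la)^C$. By continuity, $y\le\eps^{1/2}\eta_s^{-1}$ on $[0,\tau_1]$, which completes the proof.
\end{proof}

Let $\tau_2$ be the minimum of $\tau_1$ and the first time after which \eqref{sq} fails. Then $\tau_2=\tau_1$ with overwhelming probability.

\subsection{Pointwise bounds for the resolvent kernel}
We first estimate the rows and columns of the kernel.

\begin{lem}\label{rows}
Let $2n/(n-1)\le q<\infty$, and let $\tau\le\tau_2$ be a stopping time. Assume that $\int_0^s\|Y\|_{1\to q}\,ds'\le\phi\,\eta_s^{-r}$ for $s\le\tau$, where $\phi$ and $r\ge0$ are deterministic and $r$ is fixed. Then, uniformly for $s\le\tau$,
\[
\|A_s\|_{1\to q}^2+\|A_s\|_{q'\to\infty}^2\prec1+N^{2/q-1}\eta_s^{-1}+\phi^2\eta_s^{-2r}.
\]
\end{lem}

\begin{proof}
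By \eqref{AF} and the symmetry of $F$, it suffices to bound $\|F_s(\cdot,x)\|_q^2$ for fixed $x$. The quadratic variation of $X(y,x)$ grows at a rate at most
\[
\Sigma(y)=\int|A(w,y)|^2|A(w,x)|^2dw.
\]
By \eqref{a1}, the kernel $|A(w,y)|^2$ differs from $U^+$ by $O(\la^{-1/3}\eta_s^{-1})$ in $\|\cdot\|_{\rm S}$. After subtracting $\gamma\eta_s^{-1}J$, it thus has norm $O(\theta_s\eta_s^{-1})$ on $L^2$, and norm $O(\eta_s^{-1})$ on $L^1$ and $L^\infty$. By interpolation its norm on $L^{q/2}$ is $O(\theta_s^c\eta_s^{-1})$, with $c=c(q)>0$. Using \eqref{a1} and \eqref{ell2}, we obtain
\[
\|\Sigma\|_{q/2}\le CN^{2/q-1}\eta_s^{-2}+C\theta_s^c\eta_s^{-1}\big(1+\|F(\cdot,x)\|_q^2\big).
\]

Fix $k\ge1$, and let $\psi(s)$ be the $L^k$ norm, with respect to the probability measure, of $1+\sup_{s'\le\min(s,\tau)}\|F_{s'}(\cdot,x)\|_q^2$. Lemma \ref{initial}(i) gives $\|F_0(\cdot,x)\|_q^2\le C\log\la$. By \eqref{ito}, (M3) and Minkowski's inequality,
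\[
\psi(s)\le C_k\Big(\log\la+N^{2/q-1}\eta_s^{-1}+\phi^2\eta_s^{-2r}+\int_0^s\theta_{s'}^c\eta_{s'}^{-1}\psi(s')\,ds'\Big).
\]
Now
\[
\int_0^T\theta_s^c\eta_s^{-1}ds\le C+C\log(\eta_0/\eta_*)+C\eps^{c/2}\log\la\le C\log\log\la.
\]
Gr\"onwall's inequality therefore costs only a power of $\log\la$. Since $k$ is arbitrary, Markov's inequality gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}{\rm(i)}]
Interpolating in \eqref{a4}, we get $\|Y\|_{1\to4}\le C\eps\eta_s^{-5/4}$. Lemma \ref{rows} applies with $q=4$, $\phi=C\eps$ and $r=1/4$. Thus, for $s\le\tau_2$,
\[
\int|A(w,x)|^2|A(w,y)|^2dw\le\|A\|_{1\to4}^4\prec1+N^{-1}\eta_s^{-2}+\eps^4\eta_s^{-1}.
\]
The time integral of the right side is at most $C(\kappa^2+(N\eta)^{-1}+\eps^4\log\la)\le C\eps^4\log\la$, by \eqref{range}. Hence (M1) gives
\begin{equation}\label{Xsmall}
\sup_{s\le\tau_2}\|X_s\|_{1\to\infty}\prec\eps^2.
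\end{equation}

The diagonal of $FvF$ is $U^-v$, and $\la^{-1/3}\le\eps^2$. By \eqref{ito}, \eqref{a5} and \eqref{Xsmall},
\[
\sup_{s\le\tau_2}\Big\|v_s-\int_0^sU^-v\,ds'\Big\|_\infty\prec\eps^2.
\]
Fix $2\le p<\infty$. Interpolating \eqref{sq} with $\|U^-\|_{\rm S}\le C\eta_s^{-1}$, we find
\[
\int_0^{\tau_2}\|U^-\|_{p\to p}\,ds\le C\eps^{1/p}\log\la\le\tfrac12.
\]
Consequently $\|v_s\|_p\prec N^{1/p}\eps^2$. By Lemma \ref{classical}(b), $v=Kv+O(\la^{-\infty})$, and $\|K\|_{p\to\infty}\le C$. As $p$ is arbitrary, it follows that $\|v_s\|_\infty\prec\eps^2$.

Returning to \eqref{a5} and using \eqref{a1}, we get $\|Y\|_{1\to\infty}\prec\eps^2\eta_s^{-1}$. Together with \eqref{ito} and \eqref{Xsmall}, this gives $\|R_s\|_{1\to\infty}\prec\eps^2$ on $[0,\tau_2]$. So, with overwhelming probability, the threshold $\eps$ is not reached, and $\tau_2=\tau_1=T$.
\end{proof}

\subsection{$L^{q'}\to L^q$ bounds for the resolvent}
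The next lemma bounds the operator norm of the martingale in terms of the rows of $A$.

\begin{lem}\label{chain}
Let $2<q<\infty$, let $\tau\le\tau_1$ be a stopping time, and let $1\le L_1,L_2\le\la^C$ be numbers such that
\[
\sup_{s\le\tau}\|A_s\|_{q'\to\infty}^2\le L_1,\qquad\int_0^\tau\|A_s\|_{q'\to2}^2\,ds\le L_2.
\]
Then $\sup_{s\le\tau}\|X_s\|_{q'\to q}\prec(L_1L_2)^{1/2}$.
\end{lem}

\begin{proof}
By polarization it suffices to bound $\langle X_sf,f\rangle$, simultaneously for all real $f$ with $\|f\|_{q'}=1$. We shall approximate $f$ by sampling. Expectation with respect to the sampling is denoted by $\mathbf E$.

Let $x$ be a random point with density $|f|^{q'}$, and let $\nu=f(x)|f(x)|^{-q'}\delta_x$. Then $\mathbf E\nu=f$, and by H\"older's inequality,
\[
\mathbf E|A_s\nu(w)|^2=\int|A_s(w,x)|^2|f(x)|^{2-q'}dx\le L_1.
\]
Replace $\nu$ by $0$ when $|f(x)|<\la^{-C_0}$. Otherwise round its point and its weight to grids of mesh $\la^{-3C_0}$. Now $\nu$ takes values in a set $\mathcal D$, independent of $f$, with $\log|\mathcal D|\le C\log\la$. Given $C_1$, we can choose $C_0$ so large that $\tilde f=\mathbf E\nu$ satisfies
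\begin{equation}\label{sample}
\|\Pi(\tilde f-f)\|_2\le\la^{-C_1},\qquad\mathbf E|A_s\nu(w)|^2\le2L_1.
\end{equation}
Recall that $A=A\Pi$ and $X=\Pi X\Pi$ have norms bounded by a fixed power of $\la$. We take $C_1$ so large that errors of size $\la^{-C_1}$ in $\Pi f$ have a negligible effect on $Af$ and $\langle Xf,f\rangle$.

Let $\ell_*$ be the integer part of $C_2\log\la$, with $C_2$ large, and put $\rho_\ell=(2^{-\ell}L_1)^{1/2}\log^2\la$. For any sequence $\nu_1,\nu_2,\ldots$ in $\mathcal D$ and $0\le\ell\le\ell_*$, define
\[
u_\ell(s,w)=2^{-\ell}\sum_{i\le2^\ell}[A_s\nu_i(w)]_\ell,
\]
where $[y]_\ell=y$ if $|y|^2\le2^\ell L_1$, and $[y]_\ell=0$ otherwise. For $\ell=\ell_*$ there is no truncation, so $u_{\ell_*}=A_s\hat f$, where $\hat f$ is the average of the first $2^{\ell_*}$ terms of the sequence. Set
\[
h_{-1}=0,\qquad h_\ell=u_\ell^2\,1_{\{|u_\ell|\ge2\rho_\ell\}}\quad(0\le\ell<\ell_*),\qquad h_{\ell_*}=u_{\ell_*}^2.
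\]
These processes are predictable, and
\[
\langle X_s\hat f,\hat f\rangle=-\sum_{\ell=0}^{\ell_*}\int_0^s\!\!\int_M(h_\ell-h_{\ell-1})\,dW.
\]
There are at most $|\mathcal D|^{2^\ell}$ possibilities for the process $h_\ell-h_{\ell-1}$. Let $C_3$ be a large constant, and apply (M1) to each of them with $t=2^{\ell/2}\log\la$. We find that, with overwhelming probability, every sequence for which
\begin{equation}\label{good}
\int_0^\tau\|h_\ell-h_{\ell-1}\|_2^2\,ds\le C_3\rho_\ell^2L_2,\quad0\le\ell\le\ell_*,
\end{equation}
satisfies
\[
\sup_{s\le\tau}|\langle X_s\hat f,\hat f\rangle|\le C\sum_\ell2^{\ell/2}\rho_\ell L_2^{1/2}\log\la\le C(L_1L_2)^{1/2}\log^4\la.
\]

It remains to show that, for a fixed Brownian path and a given $f$, some sequence satisfies \eqref{good} and $\|\Pi(\hat f-\tilde f)\|_2\le\la^{-C_1}$. Take independent copies of $\nu$. For $C_2$ large, the last inequality holds with probability at least $3/4$, by Chebyshev's inequality.

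Let $u=A_s\tilde f(w)$. By \eqref{sample}, the truncation changes the mean by at most $2(2^{-\ell}L_1)^{1/2}$. Bernstein's inequality for bounded independent variables then shows that, for each $(s,w)$,
\begin{equation}\label{close}
|u_\ell-u|\le\rho_\ell,\quad0\le\ell\le\ell_*,
\end{equation}
except with probability $O(\la^{-\infty})$. By Fubini's theorem we can choose the sequence so that, in addition, \eqref{close} holds off a set of $(s,w)$ of measure $O(\la^{-\infty})$. This set contributes negligibly to \eqref{good}, since the $h_\ell$ are bounded by a power of $\la$.

Assume that \eqref{close} holds, and let $0\le\ell<\ell_*$. If $|u_\ell|\ge2\rho_\ell$, then $|u_\ell|\le2|u|$; otherwise $|u|\le3\rho_\ell$. In both cases
\[
|h_\ell-u^2|\le3\rho_\ell|u|.
\]
Also $|h_{-1}-u^2|\le\rho_0|u|$ by \eqref{sample}, and $|h_{\ell_*}-u^2|\le2\rho_{\ell_*}|u|+\rho_{\ell_*}^2$. Since $\int_0^\tau\|u\|_2^2\,ds\le CL_2$, and $N\rho_{\ell_*}^2\le1$ for $C_2$ large, we obtain \eqref{good}.
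\end{proof}

\begin{proof}[Proof of Proposition \ref{main}{\rm(ii)}]
The case $q=\infty$ follows from (i). Let $q_n\le q<\infty$, $\Lambda=1+N^{2/q-1}\eta^{-1}$ and $0<\omega\le a/2$. Let $\tau_3$ be the minimum of $\tau_2$ and the first time at which $\|F_s\|_{q'\to q}=\la^{4\omega}\Lambda$. For $s\le\tau_3$, \eqref{ward} gives
\[
\|A\|_{q'\to2}^2\le\la^{4\omega}\Lambda\eta_s^{-1}.
\]
By \eqref{a3}, and since $\eps\la^{2\omega}\le1$, it follows that
\[
\|Y\|_{1\to q}\le C\Lambda^{1/2}\eta_s^{-1},\qquad\|Y\|_{q'\to q}\le C\la^{2\omega}\Lambda\eta_s^{-1}.
\]
Lemma \ref{rows}, with $r=0$ and $\phi=C\Lambda^{1/2}\log\la$, gives $\|A_s\|_{q'\to\infty}^2\prec\Lambda$. We stop the process once more if this quantity reaches $L_1=\la^{2\omega}\Lambda$, which with overwhelming probability has no effect. Lemma \ref{chain}, with $L_2=C\la^{4\omega}\Lambda\log\la$, then gives $\|X_s\|_{q'\to q}\prec\la^{3\omega}\Lambda$.

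By \eqref{ito} and Lemma \ref{initial}(i), we conclude that $\|F_s\|_{q'\to q}\prec\la^{3\omega}\Lambda$ on $[0,\tau_3]$. Hence $\tau_3=T$ with overwhelming probability. As $\omega$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\subsection{Derivation of the uniform resolvent estimate}
Let $n>m$ and $q=2n/(n-m)$, so that $q>q_n$. We may assume that $\delta\le1/2$. Take $\eta=\la^{\delta-m}$ and $a=1/(4n+4)$. Then \eqref{range} holds.

Choose $q_1\in[q_n,q)$ so close to $q$ that $N^{2/q_1-1}\le\eta$. By Proposition \ref{main} and Lemma \ref{initial}(i),
\[
\|R_T\|_{q_1'\to q_1}\prec1,\qquad\|R_T\|_{1\to\infty}\le\la^{-a}.
\]
The Riesz--Thorin theorem gives $\|R_T\|_{q'\to q}\le1$ with overwhelming probability. Since $\la\Im z_0^{1/m}\ge1$, the estimate \eqref{res} of \cite{KU} for $(-\Delta_g)^{m/2}$ gives $\|F_0\|_{q'\to q}\le C$. Also $\|B\|_{q'\to q}\le C$ by Sobolev's inequality. In view of \eqref{ell2}, the operator $G=(Q^m-EV-z)^{-1}$ thus satisfies, with overwhelming probability,
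\[
\|G\|_{q'\to q}\le C,\qquad\|G\|_{2\to q}^2=\|G\|_{q'\to2}^2\le C\eta^{-1}.
\]
Now $\|\eta GV\|_{2\to2}\le1/2$, and
\[
(\cP-z)^{-1}=\big(G+i\eta\,GV(I-i\eta GV)^{-1}G\big)(1+V).
\]
Therefore
\begin{equation}\label{line}
\|(\cP-E-i\eta)^{-1}\|_{q'\to q}\le C.
\end{equation}
By a union bound, \eqref{line} holds simultaneously for all $E$ in a net of mesh $\eta/10$ in $[1/2,3]$. The same perturbation argument extends it to all $E\in[1/2,3]$.

It remains to treat $\Im z>\eta$. By Sobolev's inequality, $(1+\cP)^{-1/2}$ is bounded from $L^2$ to $L^q$, uniformly in $\la$. Hence
\begin{equation}\label{mult}
\|h(\cP)\|_{q'\to q}\le C\sup_{t\ge0}(1+t)|h(t)|.
\end{equation}
Let $\varphi\in C_0^\infty((1/2,3))$ be equal to $1$ near $[1,2]$. Applying \eqref{line}, and \eqref{mult} with $h(t)=(\varphi(t)-\varphi(E))/(t-E-i\eta)$, we see that
\[
\|\varphi(\cP)(\cP-z)^{-1}\|_{q'\to q}\le C
\]
on the whole line $\Im z=\eta$. This operator is holomorphic for $\Im z>0$ and tends to zero at infinity. By the maximum principle, the bound holds for all $\Im z\ge\eta$. For $1\le\Re z\le2$, the remaining part $(1-\varphi(\cP))(\cP-z)^{-1}$ is bounded by \eqref{mult}. The case $\Im z\le-\eta$ follows by complex conjugation. Since $\la^m\eta=\la^\delta$, Theorem \ref{thm1} is proved.

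\section{Bounds for eigenfunctions. Proof of Theorem \ref{thm2}}\label{sec3}

We keep the rescaled notation, and allow any $n\ge2$. The estimate to be proved becomes
\begin{equation}\label{goal}
\|1_I(\cP)\|_{2\to q}^2\prec|I|+N^{2/q-1},\quad I\subset[1,2],
\end{equation}
simultaneously for all intervals $I$.

Assume first that $I=[E,E+\eta]$, with $z=E+i\eta$ as in \eqref{range}. Let $S=1_I(\cP)$ and $H=Q^m-EV$, and let $A$ and $B$ be the operators at time $T$, with $W_T=-EV$. Then
\[
(H-z)S=(1+V)S(\cP-E)S-i\eta S,
\]
so that $\|(H-z)S\|_{2\to r}\le C\eta\|S\|_{2\to r}$ for $r=2$ and $r=q$. We also have
\[
\beta S=A^t(H-z)S,\qquad(I-\beta)S=B\big((H-z)S+EVS\big).
\]
Adding these identities, we obtain
\[
\|S\|_{2\to q}\le C\eta\|A\|_{q'\to2}+C(\eta+\|V\|_\infty)\|S\|_{2\to q}.
\]
The last term is finite and can be absorbed. By \eqref{ward} and Proposition \ref{main}(ii),
\[
\|S\|_{2\to q}^2\le C\eta\|F_T\|_{q'\to q}\prec\eta+N^{2/q-1}.
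\]
A union bound gives this simultaneously for all dyadic $\eta$ in the range \eqref{range} and all $E\in\eta\mathbb Z\cap[1/2,3]$.

Each interval with $\eps^{-4}N^{-1}\le|I|\le\kappa^2$ is covered by boundedly many of these intervals, of comparable length. A shorter interval may be enlarged to length $\eps^{-4}N^{-1}$. This costs a factor $\la^{4a}$ in \eqref{goal}, and $a>0$ is arbitrarily small. A longer interval is covered by $O(|I|\kappa^{-2})$ intervals of length $\kappa^2$. The squared norms are subadditive by orthogonality, and $N^{2/q-1}\le\kappa^2$ for $q\ge q_n$. So \eqref{goal} holds in this case too, which proves \eqref{proj}. Taking $q=\infty$ and letting $I$ be a point, we obtain the bound for eigenfunctions. This proves Theorem \ref{thm2}.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\mathcal O_k$ be the set of $f$ for which there is $\la\ge k$ such that $\|u\|_{L^\infty}<\la^{1/k}\|u\|_{L^2}$ for every eigenfunction of $-\Delta_{e^fg}=-e^{-f}\Delta_g$ with eigenvalue in $[\la^2,2\la^2]$.

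Let $f_i\to f$ uniformly. By elliptic regularity, any sequence of normalized eigenfunctions for the metrics $e^{f_i}g$, with eigenvalues in this interval, has a subsequence converging uniformly to a normalized eigenfunction for $e^fg$, with eigenvalue in the same interval. Hence $\mathcal O_k$ is open.

If $f$ is smooth, Theorem \ref{thm2}, applied to the metric $e^fg$, shows that $f+\log(1+V_\la)\in\mathcal O_k$ with overwhelming probability. By \eqref{small}, the perturbation tends to zero in $C^\alpha$. Hence $\mathcal O_k$ is dense, and $\bigcap_k\mathcal O_k$ is the required residual set.
\end{proof}

\end{document}
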